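\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ex}{\mathbf}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathfrak T}
\newcommand{\W}{\mathcal W}

\begin{document}

\noindent\textbf{\Large A topological vertex for compact Calabi--Yau threefolds}

\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

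\noindent{\em Abstract.} The topological vertex computes the Gromov--Witten invariants of a toric Calabi--Yau threefold, in all genera at once, as a sum over partitions on a trivalent graph. We prove a formula of this kind for compact Calabi--Yau threefolds. It applies to the smooth fibre of any projective toric degeneration with simple singularities, and in particular to the quintic. In each degree, the partition function is a finite sum over tropical curves in the singular integral affine base, with partitions on the discriminant. Ends of tropical curves act by the quantum torus operators of Do and Parker, and positive vertices of the discriminant carry the topological vertex. We calculate the remaining ingredient, the negative vertex, which is diagonal in the Schur basis with quantum hook products as entries.

\vspace{12pt} \hrule \vspace{12pt}
\setcounter{tocdepth}{1}
\tableofcontents
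\vspace{12pt} \hrule

\section{Introduction}

The topological vertex of Aganagic, Klemm, Mari\~no and Vafa~\cite{AKMV}, put on a mathematical footing by Li, Liu, Liu and Zhou~\cite{LLLZ}, expresses the partition function of a toric Calabi--Yau threefold as a sum over partitions on a trivalent graph. No compact Calabi--Yau threefold is toric. The Strominger--Yau--Zaslow picture nevertheless attaches a trivalent graph to many of them, namely the discriminant $\Delta$ in the integral affine base $B$ of a torus fibration~\cite{Gr01}. Its vertices are of two kinds. For the quintic, $B$ is a 3-sphere and $\Delta$ has 50 positive and 250 negative vertices.

Do and Parker~\cite{DP} realised the topological vertex as the relative Gromov--Witten invariant of a positive vertex, and showed that tropical curves ending on $\Delta$ act through a quantum torus Lie algebra. We calculate the negative vertex, and prove that these local pieces assemble into the Gromov--Witten theory of a compact threefold.

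Put $q^{1/2}=e^{i\hbar/2}$ and $[n]_q=2\sin(n\hbar/2)$. For a partition $\lambda$ with contents $c(\square)$ and hook lengths $h(\square)$, put
\[
\kappa_\lambda=2\sum_{\square\in\lambda}c(\square)\ ,\qquad
h_\lambda=q^{\kappa_\lambda/4}\prod_{\square\in\lambda}\big(q^{h(\square)/2}-q^{-h(\square)/2}\big)\ .
\]
Write $Z_X=\exp\sum_{g,\,\beta\neq0}N_{g,\beta}\,\hbar^{2g-2}Q^\beta$ for the Gromov--Witten partition function without constant maps. Our main result is the following, proved as Theorems~\ref{negative} and~\ref{main}.

\begin{thm*}
Let $X$ be the smooth fibre of a projective toric degeneration of Calabi--Yau threefolds with simple singularities, for example a quintic. Then
\[
Z_X=\sum_{\Gamma}\frac{Q^{\beta(\Gamma)}}{a(\Gamma)}\;m_q(\Gamma)
\sum_{\substack{\text{partitions}\\ \text{on }\Delta}}\ \prod_{\text{ends}}W_v\prod_{\text{bends}}F
\prod_{\substack{\text{positive}\\ \text{vertices}}}\T^+\prod_{\substack{\text{negative}\\ \text{vertices}}}\T^-\ ,
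\]
with finitely many terms in each degree. The negative vertex is
\[
\T^-(\lambda,\mu,\nu)=\delta_{\lambda\mu}\,\delta_{\lambda\nu}\,h_\lambda\ .
\]
\end{thm*}

Here $\Gamma$ runs over trivalent tropical curves with ends on $\Delta$. They are obtained from the rigid tropical curves in $B$ by a finite sequence of displacements, which is needed only for curves in special position. The number $a(\Gamma)$ is a symmetry factor, and $m_q(\Gamma)$ is a lattice multiplicity with a factor $[n]_q/n$ for each trivalent vertex. The operators $W_v$, the framing factors $F$ and the topological vertex $\T^+$ are written out in Proposition~\ref{rules}. So every term is an explicit rational function of $q^{1/2}$, and no integrals over moduli spaces remain.

Tropical correspondence theorems for toric varieties go back to Mikhalkin~\cite{Mik} and Nishinou--Siebert~\cite{NS}, with all-genus versions due to Parker~\cite{3d} and Bousseau~\cite{Bou}. Arg\"uz and Gross treat rational curves in blowups of toric varieties~\cite{AG}, and Mak and Ruddat study tropical lines in the base of the quintic~\cite{MakR}. The higher genus theory of the quintic has been approached by degeneration~\cite{MP,PP} and by localisation~\cite{CGL}, but these methods do not count curves in $B$. Hayashi, Jefferson, Kim, Ohmori and Vafa proposed, on physical grounds, a modified vertex formalism for the mirror quintic~\cite{HJKOV}. Up to framing, our formula for $\T^-$ is the pair of pants in the equivariant theory of local curves~\cite{AOSV,BP}. Here it arises in a threefold with no torus action.

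The geometric and combinatorial setup occupies Sections~\ref{models} and~\ref{webs}.
\begin{itemize}
\item In Section~\ref{models}, we resolve a toric degeneration so that only five local models occur. The resolution makes every edge of $\Delta$ bend. These bends later confine the curves travelling along $\Delta$ to a single Fock space.
\item In Section~\ref{webs}, we describe the tropical curves to be counted and prove that there are finitely many in each degree.
\end{itemize}

The calculation occupies Sections~\ref{gluing} to~\ref{compact}.
\begin{itemize}
\item In Section~\ref{gluing}, we reduce $Z_X$ to the invariants of a short list of elementary vertices.
\item In Section~\ref{state}, we put the results of Do and Parker in the form that we need.
\item In Section~\ref{neg}, we calculate the negative vertex by cancelling it against a positive vertex.
\item In Section~\ref{compact}, we prove the formula for $Z_X$.
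\end{itemize}

As in~\cite{DP}, Gromov--Witten invariants are those defined by Parker using exploded manifolds~\cite{vfc}. The main results that we take from that theory are collected in Theorem~\ref{parker}.

\section{From toric degenerations to log Calabi--Yau models}\label{models}

We consider projective pairs with simple normal crossing boundary, up to blowups of boundary strata. Such a blowup refines the explosion of the pair, and changes neither its tropical part nor its invariants. By the {\bf model} at a point $p$ of the tropical part we mean the tropical completion at $p$. If $p$ is a vertex of the dual complex of a degeneration, this is the corresponding component, relative to the other components.

\subsection{Five local models}

The first four models come from~\cite[Sections 2--4]{DP}. Let $U$ be $\C\times(\C^*)^2$, $\C^2\times\C^*$ or $\C^3$, and let $f$ be the product of the coordinates on the factors $\C$. Take a toric compactification $\bar U$ to which $f$ extends with no new zeros, with boundary $f^{-1}(1)\cup(\bar U\setminus U)$. Let $\Lambda\cong\Z^2$ be the cocharacter lattice of the torus preserving $f$. The tropical part has an integral affine structure away from a union $\Delta$ of zero, two or three rays. Their primitive generators $w\in\Lambda$ are the framings.
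\begin{itemize}
\item The {\bf flat} model has $U=\C\times(\C^*)^2$. It refines the exploded torus $\ex T^3$.
\item The {\bf straight} model has $U=\C^2\times\C^*$ with opposite framings. It refines $\ex Y\times\ex T$, where $\ex Y$ is the exploded surface with interior $\C^2\setminus\{xy=1\}$.
\item A {\bf bend} has $U=\C^2\times\C^*$ with any other framings.
\item A {\bf positive vertex} has $U=\C^3$.
\item The {\bf negative vertex} is the blowup of $\PP^2\times\PP^1_x$ along $\{1+u_1+u_2=0\}\times\{0\}$, relative to the strict transform of the toric boundary. Its interior is $\{xy=1+u_1+u_2\}\subset\C^2\times(\C^*)^2$. Its tropical part is $\R^2\times\R$, and $\Delta$ is a tropical line in $\R^2\times0$.
\end{itemize}
Away from the apex of each of these cones, the model is straight on $\Delta$ and flat elsewhere.

Consider an end of a curve with contact vector $v=kv_0$, where $v_0$ is primitive. If $v$ does not point along $\Delta$, its evaluation space is a torus $\ex T^2$ with lattice $\Z^3/\Z v_0$. If $v=kw$ points along $\Delta$, its evaluation space is $\ex Y$. In both cases the tropical part of the evaluation space parametrises the rays with asymptotic direction $v$.

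The fibre $f=0$ of $\ex Y$ consists of two curves $E,E'$ with $E^2=E'^2=-1$ and $E\cdot E'=1$. Their tropical parts are rays in directions $n$ and $-n$, where $(w,n)$ is a basis of the lattice $\Lambda$ of the straight model along the ray. A {\bf side} of the ray is a choice of sign for $n$, or equivalently a choice of $E$. A side extends through a bend. At the negative vertex we always use, on all three rays, the side $n$ pointing towards $x=\infty$.

\begin{defn}\label{syz}
An {\bf SYZ degeneration} of $X$ is a projective simple normal crossing degeneration $\mathcal X$ of $X$ with the following properties. The model at every point of its dual complex $B$ is one of the five above, so that $B$ is an integral affine manifold away from a graph $\Delta$. Moreover, every {\bf arc} contains a bend, where an arc is a component of $\Delta$ with its trivalent vertices removed.
\end{defn}

\subsection{Resolving a toric degeneration}

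We use the following description of a toric degeneration of threefolds with simple singularities~\cite[Section 2]{GS}, which may be taken as the definition.

The central fibre is a reduced union of toric varieties glued along toric strata. Each cell $\tau$ of the dual complex corresponds to a torus orbit $T_\tau$. Away from a hypersurface $Z_\tau=\{f_\tau=0\}\subset T_\tau$, the family is locally the product of $T_\tau$ with the toric family given by the cone over $\tau$. If $Z_\tau$ is nonempty, then $\tau$ is an edge or a polygon, and the Newton polytope of $f_\tau$ is a unimodular simplex. In this case there is a unimodular segment or triangle $\nabla_\tau$, parallel to $\tau$, whose normal fan is refined by that of $\tau$. Near $Z_\tau$, the family is \'etale locally the product of $Z_\tau$ with the toric variety of the cone generated by
\begin{equation}\label{cayley}
\tau\times\{(1,0)\}\quad\text{and}\quad\nabla_\tau\times\{(0,1)\}\ ,
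\end{equation}
where the last two coordinates are the orders of the parameter $t$ and of $f_\tau$.

Log smooth resolutions of such families are also studied in~\cite{CGR,Gon}. We need one with particular local models.

\begin{prop}\label{resolve}
The smooth fibre of a projective toric degeneration with simple singularities has an SYZ degeneration.
\end{prop}

\begin{proof}
Slice the cone~\eqref{cayley} where $t$ has order 1. The slice is $\tau+C(\nabla_\tau)$, where $C(\nabla)$ is the cone over $\nabla\times\{1\}$. We subdivide these polyhedra by the following operation.

Points of the dual complex are monomial valuations. Given a rational polytope $K$ in the relative interior of a bounded cell, {\em pull} $K$ by taking the normalised blowup of the ideal of functions with valuation at least $m$ on $K$, for $m$ sufficiently divisible. This is globally defined, projective, and an isomorphism away from $t=0$. In each chart, it is the subdivision defined by the least nonnegative concave function equal to 1 on $K$. If $K$ is a point, it is the star subdivision. If $K$ is interior to a polygon $\sigma$, it replaces $\sigma+C(\nabla)$ by the cells
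\begin{equation}\label{pull}
K+C(\nabla)\quad\text{and}\quad\conv(K^\nu\cup\sigma^\nu)+C(\nabla^\nu)\ ,
\end{equation}
where the superscript denotes the face on which a covector $\nu\neq0$ is maximal.

Choose a rational interior point $b_\omega$ on every edge $\omega$ with $Z_\omega\neq\emptyset$. Suppose that $\tau$ is a polygon and $\nabla_\tau$ is a triangle. Pull a small homothetic copy of $\nabla_\tau$ inside $\tau$, and then its barycentre $b$. Let $\nabla'$ be an edge of $\nabla_\tau$, with direction $n$. By~\eqref{pull}, the cells with recession cone $C(\nabla')$ lie over a triangle with apex $b$ and over a trapezoid joining its base to an edge $\omega$ of $\tau$. Draw a rational broken line through the interior of this region from $b$ to $b_\omega$, meeting each line parallel to $n$ at most once, whose primitive directions $w$ all satisfy $|w\wedge n|=1$. This is possible because the triangle contains such a segment from $b$ to its base, and within the trapezoid we can zigzag. If $\nabla_\tau$ is a segment, draw such a line from $b_\omega$ to $b_{\omega'}$ in the trapezoid between the two edges of $\tau$ parallel to it. In both cases we include at least one corner, and we are free to prescribe the directions at the points $b_\omega$.

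Through each corner inside a trapezoid, pull a chord parallel to $n$, long enough that the two new trapezoids still contain the line. Then pull the points where the lines meet these chords and the bases of the triangles, and the points $b_\omega$. The maximal unbounded cells are now of four kinds:
\[
b+C(\nabla_\tau)\ ,\qquad b_\omega+C(\nabla_\omega)\ ,\qquad(\text{segment of a line})+C(\nabla')\ ,\qquad(\text{bounded cell})+(\text{ray})\ .
\]
In each case the recession cone is unimodular, and the lattice splits along the two summands. In the third case this uses $|w\wedge n|=1$. So each chart is the product of an affine space with the toric family of a bounded cell, and the family is log smooth. Base change and toroidal subdivision make it projective and semistable~\cite{KKMS}, and only refine the models.

Let $\Delta$ be the union of the broken lines. At a point $p$ interior to a polygon $\tau$, the component is a variety with a 2-torus action over $\bar T_\tau=\PP^1$. It is a toric bundle away from the point $Z_\tau$, and near $Z_\tau$ its fan is the star of $p$ in our subdivision. These fans determine the variety~\cite{AHS}, and up to boundary blowups they are the fans of $f:\bar U\to\PP^1$. So the model is a positive vertex at $b$, a bend at each corner, straight elsewhere on $\Delta$, and flat off $\Delta$.

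At $b_\omega$, the component compactifies $\{xy=f_\omega\}$. The compactification is toric away from the ends of $Z_\omega$, and at each end it is the straight model for the direction of the corresponding line. If $f_\omega$ is a binomial, this is a straight model or a bend. If $f_\omega$ is a trinomial, note that adding $n$ to one of the three directions changes the order of $x$ along the corresponding divisor by one. Prescribe the directions so that the three orders sum to zero. After multiplying $x$ by a monomial they all vanish, and we have the negative vertex. At every remaining point, the component is a toric bundle over a toric stratum, so the model is flat.
\end{proof}

\subsection{The quintic}\label{quintic}

Gross constructs toric degenerations of Batyrev--Borisov complete intersections in~\cite{Gr05}. We check the description~\eqref{cayley} directly for hypersurfaces.

Let $P$ be the anticanonical polytope of a smooth toric Fano fourfold. Suppose that $P$ has a regular unimodular triangulation, as it does for $\PP^4$. Restrict this triangulation to $\partial P$ and cone from the origin, using positive integral heights $\rho(m)$ on $\partial P$ and height 0 at the origin. In the dual degeneration of the fourfold, take the hypersurface
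\[
1+t\sum_{m\in\partial P\cap\Z^4}c_m\,t^{\rho(m)}z^m=0
\]
with general coefficients.

A simplex $\alpha\subset\partial P$ of the triangulation is dual to a cell $A+\R_{\geq0}\nabla$. Here $A$ is bounded, and $\nabla$ is the face of the polar polytope on which $\alpha$ takes the value $-1$, which is a unimodular simplex parallel to $A$. The ambient chart is the product of a torus $T_\alpha$ with the toric variety of the cone generated by $A\times\{(1,0)\}$ and $\nabla\times\{(0,1)\}$. The last two coordinates are the orders of $t$ and of $\phi=t^{-\rho(m_0)}z^{-m_0}$, for a vertex $m_0$ of $\alpha$. The hypersurface is $\phi=-tg$, where $g$ restricts on $T_\alpha$ to $\sum_{m\in\alpha}c_mz^{m-m_0}$.

Near a zero of this restriction, $g$ is a coordinate, and the hypersurface is toric for the subcone where the order of $\phi$ is at least that of $t$. This is the cone~\eqref{cayley} with $\tau=A+\nabla$, $\nabla_\tau=\nabla$ and $f_\tau=g$. Where $g\neq0$, or when $\nabla$ is a point, we get the toric family of $\tau$. So Proposition~\ref{resolve} applies. For the quintic, the 50 positive vertices come from the unit segments in the edges of $P$, and the 250 negative vertices come from the triangles in its 2-faces.

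\section{Webs and diagrams}\label{webs}

Fix an SYZ degeneration. We record a tropical curve by its image, labelled with partitions, as Maulik and Ranganathan do in~\cite{MR}.

A boundary divisor $\sum a_iD_i$ on a model defines the piecewise linear function $\psi$ with value $a_i$ on the primitive vector of $D_i$. Its degree on a curve with contact vectors $v_e$ is $\sum\psi(v_e)$. Call $\psi$ nef if the divisor is nef.

\begin{defn}
A {\bf web} in $B$, or in the tropical part of a model, is a finite embedded graph $G\supset\Delta$ with straight edges of rational slope. Each edge in $\Delta$ is labelled by an integer weight $d\geq0$. Each other edge is called {\bf free}, is labelled by a nonempty partition $\mu$, and has weight $|\mu|$. At every point $p$, the weighted outgoing vectors satisfy
\begin{equation}\label{eff}
\sum_e\psi(v_e)\geq0\quad\text{for every nef $\psi$ on the model at $p$}\ .
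\end{equation}
\end{defn}

At a flat point,~\eqref{eff} is the balancing condition. The vertices of $G$ are the points where it is not locally a straight line with a constant label, together with one marked point on each component that has no such point. A web is {\bf rigid} if it has no deformation preserving its graph, directions and labels, apart from moving marked points.

The interior of each model has trivial Picard group. So a line bundle $L$ on $\mathcal X$ is represented at $p$ by a function $\psi_{L,p}$, unique up to the functions coming from units. Define the class $\beta(G)\in\operatorname{Hom}(\operatorname{Pic}\mathcal X,\Z)$ of a web in $B$ by
\[
\beta(G)\cdot L=\sum_p\sum_{e\text{ at }p}\psi_{L,p}(v_e)\ .
\]
This is the class of any holomorphic curve over $G$. We grade $Z_X$ by the same group.

\subsection{Diagrams}

The {\bf star} of a vertex $V$ is the germ of the web at $V$, regarded as a conical web in the model at $V$. Split each free ray into {\bf strands}, one for each part of its partition. A strand $e$ has a weight $k_e$ and a vector $v_e$, and its evaluation torus has a lattice $N_e\cong\Z^2$.

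A {\bf diagram} is a finite collection of stars, with a pairing of their strands and a pairing of their rays along $\Delta$. Paired objects have equal weights and come with an identification of their evaluation spaces. A web $G$ in $B$ gives a diagram by parallel transport along its edges. We put $a(G)=\prod|\Aut\mu|$, with the product over its free edges.

The flat model has a 3-dimensional group of tropical translations, the straight model has the translations along $\Delta$, and the other models have none. Translating each star of a diagram $D$, and comparing the positions of paired strands, gives a linear map
\[
A_D:\{\text{translations of the stars}\}\longrightarrow\bigoplus_{e}N_e\otimes\R\ ,
\]
with one summand for each pair.

Let $m_V$ be the number of strands at $V$, and let $r_V$ be the dimension in which translations of $V$ move these strands. Then $r_V$ is 3 at a flat vertex whose strands are not collinear, 2 at other flat vertices, 1 at a straight vertex with $m_V>0$, and 0 otherwise. So $r_V\leq m_V$, with equality exactly when $V$ is one of the following.
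\begin{enumerate}
\item[(a)] A flat vertex with three strands, which are not collinear.
\item[(b)] A flat vertex with two strands.
\item[(c)] A straight vertex with one strand.
\item[(d)] A vertex on $\Delta$ with no strands.
\end{enumerate}
Call these vertices {\bf elementary}, and call $D$ elementary if all its vertices are. The target of $A_D$ has dimension $\sum m_V$. So for every diagram that is not elementary, we can choose a {\bf displacement} $\xi=(\xi_e)$ outside the image of $A_D$. Fix such choices arbitrarily. The next definition adapts the deformations used by Parker in $\R^3$~\cite[Section 2]{3d}.

\begin{defn}\label{child}
A {\bf child} of $D$ is a collection of webs $G_V$, one in the model of each vertex $V$, that is rigid subject to the following conditions.
\begin{enumerate}
\item[(i)] The unbounded edges of $G_V$ not asymptotic in direction to a ray of $\Delta$ are made up of the strands of $V$. The positions of the two strands in a pair $e$ differ by $\xi_e$.
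\item[(ii)] For each pair of rays along $\Delta$ with weight $d$, the unbounded edges in the direction of either ray have total weight $d$. They have the same positions and labels on the two sides.
\end{enumerate}
\end{defn}

The stars of all the $G_V$ form a new diagram $D'$. Its new free edges are the bounded free edges of the $G_V$ and the pairs of free edges in~(ii). We put $a(D')=\prod|\Aut\mu|$, with the product over these new edges.

A {\bf resolved web} $\Gamma$ is a sequence $D_0,\dots,D_r$, with $r\geq0$, in which $D_0$ is a rigid web in $B$, each diagram is a child of the one before, and $D_r$ is elementary. We put $\beta(\Gamma)=\beta(D_0)$ and $a(\Gamma)=\prod a(D_j)$. Vertices and strands of $\Gamma$ will mean those of $D_r$. The vertices of types (c) and (d) form a subdivided copy of $\Delta$.

\subsection{Finiteness}

\begin{lemma}\label{finite}
There are finitely many rigid webs in each class, every diagram has finitely many children, and there is no infinite sequence of children.
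\end{lemma}

\begin{proof}
After subdivision, $B$ is a simplicial complex, and the functions associated to the components $X_i$ of the central fibre give an embedding $\Psi:B\to\R^s$. Take $L$ ample and $C$ such that all $CL\pm X_i$ are nef. By~\eqref{eff}, the failure of $\Psi(G)$ to balance at $p$ is bounded by a constant times the $L$-degree at $p$. Adding rays in coordinate directions therefore gives a balanced graph in $\R^s$ of bounded degree. Such graphs have bounded weights and slopes, and a bounded number of vertices~\cite{Yu}.

The number of points of positive $L$-degree is also bounded. At any other point, the edges of positive weight remain in one cell, on which $\Psi$ is linear. Finally, a rigid web has no vertex at which only the partition changes. So rigid webs of a given class have finitely many combinatorial types, where the type includes the cells visited. The webs of one type form a convex set, which contains at most one rigid web. The same argument applies in each model, using boundary divisors, because there the degree is fixed by the unbounded edges. This proves the first two claims.

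For the last claim, embed the cone of each model by a map $\Psi=(\psi_i)$ whose coordinates are nef. This can be done by adding a large ample divisor to the boundary components. Define the size of a vertex to be
\[
\Big(c\ ,\ \ \sum_e\sum_i\psi_i(v_e)\ ,\ \ \sum_e\|\Psi(v_e)\|\Big)\ ,
\]
where $c$ is 0 for the flat model, 1 for the straight model and 2 otherwise. The second entry is a nonnegative integer and the third is a sum of square roots of integers, so sizes are well ordered lexicographically.

Let $V'$ be a vertex of $G_V$. Its value of $c$ is at most that of $V$. Suppose that they are equal. Translate $G_V$ so that $V'$ is at the origin, and use the same $\Psi$ for $V'$ as for $V$. The second entry of $V$ exceeds that of $V'$ by the sum of the left sides of~\eqref{eff} over all other points of $G_V$ and all $\psi_i$. If this sum vanishes, then $\Psi(G_V)$ is balanced away from the origin. In that case the third entry of $V$ exceeds that of $V'$ by the total increase, along all edges, of the weighted derivative of the norm. The norm is strictly convex along any line that misses the origin. So this increase is positive unless $G_V$ is the star of $V$.

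Thus each vertex either persists, with $G_V$ a translate of its star, or is replaced by finitely many smaller vertices. Not all vertices can persist, since $\xi$ is outside the image of $A_D$. A finite multiset in a well ordered set can undergo only finitely many such replacements.
\end{proof}

By K\"onig's lemma, there are finitely many resolved webs in each class.

\section{The gluing formula for diagrams}\label{gluing}

For a list of $n$ nonzero contact vectors, let $\eta=\sum_g\hbar^{2g-2+n}ev_!(1)$ be the invariant counting connected curves. It is a refined cohomology class on the product of the evaluation spaces. We follow the normalisation of~\cite{gfgw}, so evaluation spaces are not divided by finite groups. Write $\exp\eta$ for the disconnected invariant without constant components. In a model, it is the sum over set partitions of the ends of products of classes $\eta$.

\begin{thm}[Parker]\label{parker}
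Consider explosions of projective simple normal crossing pairs, and exploded fibres of their projective semistable degenerations.
\begin{enumerate}
\item[(1)] The invariants are unchanged by refinement. They, and refined Poincar\'e duals, are constant in connected families of exploded manifolds~\cite{dre,vfc}.
\item[(2)] Let $\Theta$ be a complete complex submanifold of the product of the evaluation spaces. Then
\[
\int\exp\eta\wedge[\Theta]=\sum_\gamma\frac{\prod_ek_e}{|\Aut\gamma|}\int\prod_V\eta_V\wedge\prod_e[\mathrm{diag}_e]\wedge[\Theta_\gamma]\ .
\]
The sum is over possibly disconnected tropical curves whose ends lie in the tropical part of $\Theta$, and $\Theta_\gamma$ is the tropical completion of $\Theta$ there. The products are over internal edges $e$, of weight $k_e$, and vertices $V$, with $\eta_V$ the invariant of the model at $V$. Finitely many $\gamma$ contribute in each degree and order in $\hbar$. See~\cite[Equation~(1)]{gfgw} and~\cite[Section 7]{vfc}.
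\item[(3)] In $\ex T^3$, take three ends summing to zero, with $v_1\wedge v_2$ equal to $n>0$ times a primitive vector. Then $\eta$ is $[n]_q/n$ times the pushforward of $\ex T^3$ under the three quotient maps~\cite[Theorem 1.1]{3d}.
\end{enumerate}
\end{thm}

In our models, $\eta$ has middle degree. So if the image of $ev$ lies in a union of submanifolds of at most half the dimension, then $\eta$ is a combination of the classes of those of exactly half the dimension; see~\cite[Section 8]{DP} and~\cite{lag}.

In particular, consider connected curves in $\ex T^3$ with collinear ends, or in $\ex Y\times\ex T$ with all ends along $\Delta$. Their image under $ev$ is the small diagonal, so $\eta=0$ if there are more than two ends. With two ends of weight $k$, only the $k$-fold covered {\bf cylinders} contribute, and $\eta=\frac1k[\mathrm{diag}]$; see~\cite[Sections 10 and 11]{DP}.

Define the value of a diagram by
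\begin{equation}\label{value}
I(D)=\sum_{\boldsymbol\mu}\frac{\prod_ek_e}{|\Aut\boldsymbol\mu|}\int\prod_V\exp\eta_V\wedge\prod_e[\mathrm{diag}_e]\ .
\end{equation}
Here $\boldsymbol\mu$ assigns to each pair of rays along $\Delta$ a partition of its weight, and $e$ runs over the pairs of strands and the parts of $\boldsymbol\mu$.

\begin{lemma}\label{refine}
We have $Z_X=\sum_GQ^{\beta(G)}I(G)/a(G)$, summed over rigid webs in $B$. For a diagram that is not elementary, we have $I(D)=\sum_{D'}I(D')/a(D')$, summed over its children.
\end{lemma}

\begin{proof}
For the first identity, apply Theorem~\ref{parker}(2) to the exploded central fibre, with no ends. For the second, translate the diagonal of each pair of strands in~\eqref{value} by an element of $\ex T^2$ with tropical part $\xi_e$. This does not change its class. Now apply Theorem~\ref{parker}(2) to the disjoint union of the models, with $\Theta$ the product of all the diagonals. The tropical part of $\Theta$ imposes conditions (i) and (ii) of Definition~\ref{child}, and its tropical completions are again products of diagonals. We regard the ends matched in~(ii) as internal edges, which absorbs the factor $1/|\Aut\boldsymbol\mu|$ into the automorphisms of the tropical curve.

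In both cases, it remains to group tropical curves by their images. A curve with a contracted edge does not contribute, since the length of that edge can vary. A vertex with collinear edges of the kind discussed above contributes only if it is a cylinder. Inserting or deleting a cylinder changes nothing, since the factor $1/k$ cancels the weight of the extra edge. So the image of a contributing curve is a graph with a constant partition along each edge. It satisfies~\eqref{eff}, because each vertex is represented by a holomorphic curve. It is therefore a web.

Insert a cylinder wherever an edge of the curve passes through a vertex of this web. Curves with a given image are then described by partitions of the weights on $\Delta$, together with a set partition of the parts arriving at each vertex. Isomorphisms between such curves are the permutations of equal parts on the internal edges. Summing over the set partitions gives $\exp\eta_V$ at each vertex, so the web contributes $I(G)/a(G)$, or $I(D')/a(D')$.

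If the web is not rigid, then infinitely many webs have the same diagram. The finiteness in Theorem~\ref{parker}(2) then forces this contribution to vanish.
\end{proof}

\section{The constrained state space $\mathcal H$}\label{state}

Choose a side on a ray of $\Delta$, and let $\mathcal F=\C((\hbar))[e_k,e_k':k\geq1]$. A monomial in $\mathcal F$ prescribes ends along the ray. The factor $e_k$ is an end of weight $k$ constrained by $k[E]$, and $e_k'$ is one constrained by $k[E']$. Integrating $\exp\eta$ against such constraints turns an elementary vertex on $\Delta$ into a multilinear form on $\mathcal F$, with one argument for each ray. If the vertex has a strand, of weight $k$, we constrain it by $k$ times a class meeting $\{f=0\}$ once. Note that the vector of this strand lies in $\Lambda$, by~\eqref{eff} applied to the unit $1-f$.

The straight model with no strand gives the pairing on $\mathcal F$ generated by
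\[
(e_k,e_k)=(e_k',e_k')=-k\ ,\qquad(e_k,e_k')=k\ .
\]
Its radical $\mathcal R$ is the ideal generated by the elements $e_k+e_k'$. Setting $p_k=ie_k$ identifies $\mathcal H=\mathcal F/\mathcal R$ with the ring of symmetric functions, and makes the Schur functions $s_\lambda$ orthonormal. Changing the side sends $p_k$ to $-p_k$, and so
\begin{equation}\label{side}
s_\lambda\longmapsto(-1)^{|\lambda|}s_{\lambda^t}\ .
\end{equation}

\begin{lemma}\label{sector}
Consider an elementary vertex on $\Delta$ that is not a negative vertex.
\begin{enumerate}
\item[(1)] For connected curves whose ends do not sum to zero in $\Lambda$, the class $\eta$ is a combination of products of $[E]$ and $[E']$, multiplied by $[f=0]$ if the strand is one of the ends. This applies to all curves at a bend, and to the component containing the strand at a vertex of type (c).
\item[(2)] The multilinear form of the vertex vanishes when an argument lies in $\mathcal R$.
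\end{enumerate}
\end{lemma}

\begin{proof}
All ends lie in $\Lambda$, so $f$ is constant on a connected curve. The nonzero fibres of $f$ are toric surfaces, in which the ends of a curve sum to zero. So the curves in (1) lie in $f=0$, and their evaluations lie in a union of products of curves, each of half the dimension. This gives (1).

For (2), represent one class $[E]+[E']$ by a fibre $f=c\neq0$, and constrain the other ends along $\Delta$ to $E$ or $E'$. The component through the chosen end has no other end along $\Delta$. It may contain the strand, but the strand is not parallel to $\Delta$. So its ends do not sum to zero, and no such component exists.
\end{proof}

These forms therefore descend to $\mathcal H$, where they were determined by Do and Parker. We list their values on Schur functions. For $b\neq0$, put
\[
\varepsilon_b(\lambda)=\frac1{i[b]_q}+i[b]_q\sum_{\square\in\lambda}q^{b\,c(\square)}\ .
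\]

\begin{prop}\label{rules}
Travel along $\Delta$ in the primitive direction $w$, with side $n$. Let $\lambda$ and $\lambda'$ be the partitions before and after a vertex.
\begin{enumerate}
\item[(1)] Suppose that a strand arrives with vector $v=aw+bn$, so that $b\neq0$ and $|\lambda'|=|\lambda|+a$. The form is
\[
W_v(\lambda,\lambda')=\sgn(b)\,\frac{(-1)^b}{i}\cdot
\begin{cases}
\delta_{\lambda\lambda'}\,\varepsilon_b(\lambda)&\text{if }a=0,\\
(-1)^{\operatorname{ht}S}q^{b\,c(S)}&\text{if $\lambda$ and $\lambda'$ differ by a border strip $S$},\\
0&\text{otherwise},
\end{cases}
\]
where $S$ has $\operatorname{ht}S+1$ rows and mean content $c(S)$.
\item[(2)] At a bend where the direction changes to $w+mn$, the form is
\[
F(\lambda,\lambda')=\delta_{\lambda\lambda'}\big((-1)^{|\lambda|}q^{-\kappa_\lambda/2}\big)^m\ .
\]
A straight vertex with no strand is the case $m=0$.
\item[(3)] At a positive vertex, orient $\Lambda$, and choose the sides and numbering so that $w_\ell\wedge n_\ell=n_\ell\wedge n_{\ell+1}=1$. For the framings $(w_1,w_2,w_3)=(n_3,-n_3,-n_1)$, the form $\T^+$ is given by
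\[
\sum_{\lambda,\mu}\T^+(\lambda,\mu,\nu)\,s_\lambda(p)s_\mu(p')=\frac1{h_\nu}\exp\Big(-\sum_{k\geq1}\frac{p_kp_k'+(-1)^k\varepsilon_{-k}(\nu)p_k+(-1)^k\varepsilon_k(\nu)p_k'}{k}\Big)\ .
\]
Adding $mn_\ell$ to $w_\ell$ multiplies $\T^+$ by the factor in (2) for the partition on that ray.
\end{enumerate}
\end{prop}

\begin{proof}
The operator $\W_v$ of~\cite{DP} is $\sgn(b)W_v$ when $b\neq0$. By~\cite[Remark 13.1]{DP}, it corresponds to $(-1)^b\mathcal E_a(i\hbar b)/i$ on the infinite wedge space. Since $\W_{-kw}$ is multiplication by $e_k$, the operator $\mathcal E_{-k}(0)$ is multiplication by $p_k$. The standard basis of the wedge space is therefore $s_\lambda$, and (1) lists the matrix entries of $\mathcal E_a$ from~\cite[Section 2.2]{OP}.

By~\cite[Proposition 14.1]{DP}, a bend is the unique map that fixes 1 and intertwines the $\W_v$. After the bend, $b$ is replaced by $b-am$. Adding a strip $S$ of size $a$ increases $\kappa_\lambda/2$ by $a\,c(S)$, so the map in (2) has these properties.

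By~\cite[Theorem 15.1]{DP}, the form $\T^+$ vanishes on the image of $\W_{v,1}+\W_{v,2}+\W_{v,3}$, and these equations determine it from $\T^+(\emptyset,\emptyset,\emptyset)=1$. This gives the last sentence of (3). Let $t_\nu$ be the left side of the displayed formula. The equations for $v=\pm kn_3$ read
\[
k\frac{\partial t_\nu}{\partial p_k'}=-\big(p_k+(-1)^k\varepsilon_k(\nu)\big)t_\nu\ ,\qquad
k\frac{\partial t_\nu}{\partial p_k}=-\big(p_k'+(-1)^k\varepsilon_{-k}(\nu)\big)t_\nu\ .
\]
So $t_\nu$ is $\T^+(\emptyset,\emptyset,\nu)$ times the stated exponential. For $\nu=\emptyset$ and $p=0$, the Cauchy identity and the hook formula give $\T^+(\emptyset,\mu,\emptyset)=1/h_\mu$. The framings $w_2=-n_3$ and $w_3=-n_1$ correspond under cyclic symmetry, and the framings of empty rays play no role. Hence $\T^+(\emptyset,\emptyset,\nu)=1/h_\nu$.
\end{proof}

\section{The negative vertex}\label{neg}

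We will use a degeneration that creates one positive and one negative vertex. Let $S$ be the blowup of $\PP^1_a\times\PP^1_u$ at $(0,-1)$, relative to the strict transform of the toric boundary. Its interior is $\{ab=1+u,\ u\neq0\}$. Let $D_0\subset S$ be the strict transform of $\{a=0\}$. Let $\mathcal S$ be the blowup of $S\times\C_t$ along $D_0\times\{0\}$, and let $\mathcal C\subset\mathcal S$ be the strict transform of $\{a=t\}$.

The central fibre of $\mathcal S$ is $S\cup\mathbb F_1$. Near the point where $D_0$ meets the exceptional curve, we can write $a=\alpha(1+u)$ and $t=\alpha s$, and then $\mathcal C=\{s=1+u\}$. So $\mathcal C$ is smooth and transverse to the strata. It meets $S$ in the exceptional curve, and $\mathbb F_1$ in the line $s=1+u$.

Let $\mathcal V$ be the blowup of $\mathcal S\times\PP^1_x$ along $\mathcal C\times\{0\}$, with the strict transform of the product boundary. Its central fibre has two components. The one over $\mathbb F_1$ is the negative vertex. The one over $S$ has interior $\{xyb=1+u\}$, where $a=xy$, and is a positive vertex. Record directions by the pole orders of $(x,y,b)$. The framings of the three axes are then
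\[
w_1=(1,-1,0)\ ,\qquad w_2=(-1,1,0)\ ,\qquad w_3=(0,-1,1)\ .
\]
With $n_3=(1,-1,0)$ and $n_1=(0,1,-1)$, these are the framings in Proposition~\ref{rules}(3). The third ray leads to the negative vertex, and its side $n_3$ points towards $x=\infty$.

Both the negative vertex and the central fibre of $\mathcal V$ project to surfaces by forgetting $x$. Call an edge {\bf vertical} if this projection contracts it.

\begin{lemma}\label{moment}
\begin{enumerate}
\item[(1)] The trilinear form of the negative vertex vanishes when an argument lies in $\mathcal R$.
\item[(2)] Apply the gluing formula to the negative vertex or to the central fibre of $\mathcal V$. Suppose that every end is either vertical, or points along $\Delta$ and is constrained to $E$ or $E'$. Then any web with a free edge that is not vertical contributes zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the tropical form of Menelaus' theorem. Each model that occurs projects to an oriented 2-dimensional cone, which is either $\R^2$ or the tropical part of $\ex Y$. Let $R$ be the radial vector field on this cone. Define the moment of an edge with projected vector $\bar v$ to be $\bar v\wedge R$. It is constant along the edge. The moments of the edges leaving a vertex sum to zero, either by balancing or, at the apex, because $R=0$. So the moments of the ends of any holomorphic curve in the model sum to zero.

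An end has moment zero if it is vertical, or if it is constrained to $E$, $E'$ or one of their tropical completions. For (1), represent one class $[E]+[E']$ by a fibre of $f$ on which $1-f$ has nonzero tropical part. That end has nonzero moment, so no curve satisfies the constraints.

For (2), write the contribution of the web as in~\eqref{value}, with the completed constraints inserted. Each diagonal forces the moments of its two ends to cancel. Translate the diagonal of one strand that is not vertical, so that its two moments have a nonzero sum. The contribution is unchanged. But the sum of all moments in all models is zero, so no collection of curves satisfies the new constraints.
\end{proof}

By (1), the negative vertex defines a trilinear form $\T^-$ on $\mathcal H$.

\begin{thm}\label{negative}
We have $\T^-(\lambda,\mu,\nu)=\delta_{\lambda\mu}\,\delta_{\lambda\nu}\,h_\lambda$.
\end{thm}

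\begin{proof}
We first show that $\T^-$ is diagonal. Count curves in the negative vertex with constraints $s_\lambda,s_\mu,s_\nu$ along $\Delta$, and one further end with vector $n$. Constrain this end to a translate of the subtorus parallel to the third ray of $\Delta$. We can choose the translate so that its tropical part meets only the first ray of the tropical line, or only the second. In both cases the intersection has index 1.

By Lemma~\ref{moment}(2), only webs with vertical free edges contribute. A vertical line meets $\Delta$ at most once, so by balancing every such edge continues to infinity. The web is therefore $\Delta$ with a single vertical ray attached at the chosen intersection point. By Lemma~\ref{sector}, the vertex at this point applies $W_{-n}$ to the constraint on its ray. The two choices compute the same invariant, so
\[
\varepsilon_{-1}(\lambda)\,\T^-(\lambda,\mu,\nu)=\varepsilon_{-1}(\mu)\,\T^-(\lambda,\mu,\nu)\ .
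\]
A partition is determined by its contents, so $\T^-$ vanishes unless $\lambda=\mu$. In the same way, it vanishes unless $\lambda=\nu$.

Now count curves in the fibres of $\mathcal V$ with ends only at $u=0$ and $u=\infty$, constrained by $s_\lambda$ and $s_\mu$. In the fibre over $t\neq0$, the function $a$ has no poles on such a curve, so it is constant on each component. The constraints force $a=t$. A neighbourhood of this locus is isomorphic to a neighbourhood of $f=0$ in the straight model, with the same side chosen at both ends. The invariant is therefore $(s_\lambda,s_\mu)=\delta_{\lambda\mu}$.

In the central fibre, Lemma~\ref{moment}(2) again leaves only vertical free edges. There are no vertical ends, so there are no free edges, and the two vertical rays of $\Delta$ have weight zero. Curves at the positive vertex then have ends only on the third ray, and Lemma~\ref{sector}(1) applies to them. So the two vertices are glued by the pairing on $\mathcal H$, and
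\[
\delta_{\lambda\mu}=\sum_\nu\T^+(\emptyset,\emptyset,\nu)\,\T^-(\nu,\lambda,\mu)\ .
\]
Since $\T^-$ is diagonal and $\T^+(\emptyset,\emptyset,\lambda)=1/h_\lambda$, we obtain $\T^-(\lambda,\lambda,\lambda)=h_\lambda$.
\end{proof}

\begin{remark}
Exchanging $x$ and $y$ reverses all three sides of the negative vertex and shifts one framing by one. By~\eqref{side} and Proposition~\ref{rules}(2), this requires $h_{\lambda^t}=q^{-\kappa_\lambda/2}h_\lambda$, which indeed holds. This symmetry was not used in the proof, so it checks the signs and framings.
\end{remark}

\section{The partition function of a compact threefold}\label{compact}

Let $\Gamma$ be a resolved web. To each vertex $V$ with strands, attach a lattice $\Lambda_V$ and a factor $c_V$ as follows. Here $k$ and $v_0$ are the weight and primitive direction of a strand at $V$, and $n_V$ is the divisibility of the wedge product of two of its strands.
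\[
\begin{array}{c|ccc}
\text{type}&\text{(a)}&\text{(b)}&\text{(c)}\\ \hline
\Lambda_V&\Z^3&\Z^3/\Z v_0&\Lambda/\Z v_0\\
c_V&[n_V]_q/n_V&1/k&1/k
\end{array}
\]
Each $\Lambda_V$ maps to $N_e$ for every strand $e$ at $V$. Taking the difference for each pair of strands gives a map between lattices of equal rank. Define
\[
m_q(\Gamma)=\Big|\det\Big(\bigoplus_V\Lambda_V\longrightarrow\bigoplus_eN_e\Big)\Big|\ \prod_ek_e\ \prod_Vc_V\ .
\]

The vertices of $\Gamma$ on $\Delta$ divide it into segments, each with a weight $d$. Assign a partition of $d$ to each segment, and define
\[
\langle\Gamma\rangle=\sum_{\text{partitions}}\ \prod W_v\ \prod F\ \prod\T^+\ \prod\T^-\ ,
\]
with one factor from Proposition~\ref{rules} or Theorem~\ref{negative} for each vertex on $\Delta$. If the two ends of a segment use opposite sides, apply~\eqref{side} at one of them.

\begin{thm}\label{main}
Suppose that $X$ has an SYZ degeneration. Then, for any choice of displacements,
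\[
Z_X=\sum_\Gamma\frac{Q^{\beta(\Gamma)}}{a(\Gamma)}\,m_q(\Gamma)\,\langle\Gamma\rangle\ ,
\]
where the sum is over resolved webs and is finite in each class. This applies to the smooth fibre of every projective toric degeneration with simple singularities, and in particular to the quintic.
\end{thm}

\begin{proof}
Lemmas~\ref{finite} and~\ref{refine} give $Z_X=\sum_\Gamma Q^{\beta(\Gamma)}I(D_r)/a(\Gamma)$, with finitely many terms in each class. We must show that $I(D_r)=m_q(\Gamma)\langle\Gamma\rangle$.

At a vertex of type (a) or (b), the class $\exp\eta_V$ is $c_V$ times the pushforward of the torus $\Lambda_V\otimes\ex T$. This follows from Theorem~\ref{parker}(3) and the formula for cylinders. At a vertex of type (c), every component except the one containing the strand is a cylinder. So by Lemma~\ref{sector}(1), $\exp\eta_V$ is the product of $[f=0]$ with a class on the ends along $\Delta$. The curve $f=0$ is a translate of $\Lambda_V\otimes\ex T$. The second factor has bilinear form $W_v/k$, by the normalisation of $W_v$.

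The integral~\eqref{value} therefore splits into an integral over the strands and an integral over the ends along $\Delta$. The first is the degree of the homomorphism $\prod\Lambda_V\otimes\ex T\to\prod N_e\otimes\ex T$, which is the absolute value of its determinant. Together with the factors $k_e$ and $c_V$, this gives $m_q(\Gamma)$.

For the second integral, choose a bend on each arc. By Lemma~\ref{sector}(1), its class is a combination of products of $[E]$ and $[E']$. Including the weights and symmetry factors from~\eqref{value}, it defines an element of $\mathcal F\otimes\mathcal F$. Gluing this element to a neighbouring vertex means inserting it as a constraint there. If that vertex lies on the arc, then each of its components is a cylinder or is covered by Lemma~\ref{sector}(1), so the result is again an element of $\mathcal F\otimes\mathcal F$. Continue in both directions until the arc closes up or reaches trivalent vertices.

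The integral is thus obtained by evaluating the forms of the vertices on elements of $\mathcal F$. All these forms descend to $\mathcal H$, by Lemmas~\ref{sector}(2) and~\ref{moment}(1). The pairing on $\mathcal H$ is nondegenerate, so the integral is the contraction of the forms using this pairing. In the orthonormal basis $s_\lambda$, this contraction is $\langle\Gamma\rangle$.

The last sentence of the theorem follows from Proposition~\ref{resolve} and Section~\ref{quintic}.
\end{proof}

\begin{cor}
The invariants $N_{g,\beta}$ of $X$, for all $g$ and all $\beta\neq0$, are determined by the singular integral affine manifold $(B,\Delta)$ and the piecewise linear functions $\psi_{L,p}$.
\end{cor}

\begin{remark}
Two familiar contributions can be read off from the formula. Suppose that a single strand of weight $k$ joins two segments of $\Delta$ of weight zero, arriving in the direction $\pm n$ at both, with determinant 1. Each end contributes $W_{\pm kn}(\emptyset,\emptyset)=(-1)^{k+1}/[k]_q$, and $m_q=1/k$. The total is $1/(k[k]_q^2)$, the multiple cover contribution of a rigid rational curve.

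In the quintic, each 2-face of $P$ gives a subgraph of $\Delta$ with 25 negative vertices, ending at 15 positive vertices. A web supported on this subgraph carries a single partition $\lambda$, up to transposition. Up to a sign and a power of $q^{1/2}$, it contributes $h_\lambda^{25-15}$. The exponent 10 is $2g-2$ for a plane quintic curve, as in the theory of local curves~\cite{BP}.
\end{remark}

\end{document}
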